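\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bD}{\mathbf D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{thrm}{Theorem}
\newtheorem*{coro}{Corollary}

\begin{document}

\title{Relaxation of the Weil-Petersson geodesic flow in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Weil-Petersson geodesic flow for closed surfaces of genus $g$ is studied as $g$ grows. Regular functions of the velocity are shown to relax to equilibrium, in time average, along geodesics of length $\sqrt g$ times a power of $\log g$. The length is optimal apart from the logarithm. Each positive Lyapunov exponent is shown to be $g^{-1/2}$, up to a power of $\log g$. The analysis combines genus-independent bounds for derivatives of the metric with a comparison of the endpoint distributions of free and forced geodesics.
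\end{abstract}

\section{Introduction.}

A tangent vector to the moduli space $\mathcal M_g$ at a closed hyperbolic surface $X$ is a harmonic Beltrami differential $v$. Its Weil-Petersson length is the $L^2$ norm $\|v\|$. A Weil-Petersson geodesic is thus the motion of a system with $n=6g-6$ degrees of freedom, spread over a surface of area proportional to $n$. Burns-Masur-Wilkinson proved that the motion is ergodic \cite{BMW}. Their argument gives no estimate for the time needed to approach equilibrium. We find this time for functions of the velocity, up to a power of $\log g$.

Let $\Sigma$ be the bundle of vectors with $\|v\|^2=n$, with its Liouville probability measure and geodesic flow $\varphi_t$. At this speed $v$ has mean square of order one on $X$, and time $T$ corresponds to length $T\sqrt n$. Write $\bar f$ for the average of a function $f$ over the fibers of $\Sigma\to\mathcal M_g$. We consider {\it regular} functions. Their Weil-Petersson gradient is bounded and has two bounded derivatives relative to the supremum norm for Beltrami differentials, with growth of degree $m$ allowed in the bounds; see Definition \ref{regular}. Examples are sums over short closed geodesics of a function of the length and its time derivative. Further examples are the evaluations on $v$ and $iv$ of the curvature tensor and its covariant derivatives, divided by the central limit scale $\sqrt g$.

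\begin{thrm}
Given $m\ge0$ and $p>1$, there is a $c>0$ as follows. For all large $g$, all $T\ge(\log g)^{1/c}$, each $m$-regular function $f$ and each measurable $\chi:[0,T]\to[-1,1]$,
\begin{equation}\label{main}
\Big\|\frac1T\int_0^T\chi(t)\,(f-\bar f)\circ\varphi_t\,dt\Big\|_{L^1(\Sigma)}\le\frac{1+\|f-\bar f\|_{L^p(\Sigma)}}{\min(T,g)^{c}}.
\end{equation}
\end{thrm}

For $\chi=1$ this is an effective ergodic theorem. It is a form, for a deterministic Hamiltonian system, of the Boltzmann-Gibbs principle of statistical mechanics \cite{Spohn}. The choice of $\chi$ as the sign of a correlation gives effective weak mixing.

\begin{coro}
For $f$ and $T$ as above and each measurable $h:\Sigma\to[-1,1]$, the average
\[
\frac1T\int_0^T\Big|\int_\Sigma h\cdot(f-\bar f)\circ\varphi_t\Big|\,dt
\]
is bounded by the right side of \textup{(\ref{main})}.
\end{coro}

In Section \ref{appl} we give regular functions that remain correlated up to length $c\sqrt g/\log g$. The relaxation length is therefore $g^{1/2+o(1)}$. The same length governs the divergence of geodesics.

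\begin{thrm}
There is a constant $A$ as follows. For a random unit tangent vector to $\mathcal M_g$, with probability tending to one, every plane containing the vector has curvature between $-(\log g)^A/g$ and $-(\log g)^{-A}/g$. For large $g$, each positive Lyapunov exponent of the unit speed flow for Liouville measure is between $(\log g)^{-A}g^{-1/2}$ and $A(\log g)^{1/2}g^{-1/2}$.
\end{thrm}

The estimate (\ref{main}) has three limitations. It concerns time averages, and not individual times. The bound does not improve beyond $g^{-c}$. Finally, a function of position alone is covered only when given as the divergence of a suitable vector field; see Section \ref{appl}. We do not study the static problem of finding such fields.

The proof does not use stable foliations. We write $f-\bar f$ as the divergence of a force that does no work, and we add a small multiple of the force to the geodesic equation. The forced and free paths with given endpoints are close. Their densities can be compared from either endpoint, and the two comparisons differ by the time integral of the divergence. Each ratio of densities has expectation at most one, and this bounds the integral. The main difficulty is that the logarithm of the density is a sum over $n$ directions, so that the evident bound for its gradient is of order $\sqrt n$. We bound the gradient in the supremum norm by a first application of the comparison, to forces given by cross ratios.

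Wolpert bounded the derivatives of the metric by the supremum norms of the differentiation directions, for a given topological type \cite{Weq}. That work is our starting point. Our genus-independent form of the bounds follows the use of quasi Fuchsian reciprocity \cite{Mc} and Cauchy estimates in \cite{BMW}. Genus-independent bounds for the curvature are found in \cite{WW,BW}, and the vanishing of sectional curvature in a given genus is studied in \cite{Wvan}. Burns-Masur-Matheus-Wilkinson showed that mixing is exponential in complex dimension one and at most polynomial in higher dimension \cite{BMMW2,BMMW1}. We know of no published upper bound for a relaxation time in higher dimension. Our comparison is related to Ruelle's linear response calculation \cite{Ru}, to the time reversal argument of Gallavotti-Cohen \cite{GC} and to the forward and backward martingales of Lyons-Zheng \cite{LZ}. The required facts about random surfaces are due to Mirzakhani, Petri and Zograf \cite{Mir,MP,MZ}.

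\section{Equiboundedness independent of the genus.}

We work on the Teichm\"uller space $\mathcal T$, and regard functions on $\mathcal M_g$ as invariant functions. The metric has negative curvature, and each exponential map is a diffeomorphism from its domain to $\mathcal T$ \cite{Wchern,Wniel}. Almost every geodesic is defined for all time. Constants $C,c$ are positive and independent of the surface and the genus. We write $L=\log g$ and $r=\min(1,systole^{1/2})$.

The tangent space $B(X)$ has the real inner product $\Re\int a\,\overline{a'}$ and the $L^p$ norms $\|a\|_p$. The harmonic projection has norm at most $3$ on $L^1$ and on $L^\infty$. The two norms on $B(X)$ are accordingly dual up to a constant. The mean value inequality on a unit disc of the universal cover gives
\begin{equation}\label{sup}
|a(x)|^2\le \frac{C\|a\|^2}{\min(1,\operatorname{inj}x)},\qquad \|a\|_\infty\le \frac Cr\|a\|.
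\end{equation}
By Cauchy's estimate, the derivatives of $a$ on $X$ are bounded by $C\|a\|_\infty$. Thus $\|a\|_\infty$ is at most twice the maximum over a net of $Cgr^{-4}$ points. For a standard Gaussian vector $a\in B(X)$ and an operator $M$ of norm at most one, it follows that
\begin{equation}\label{gauss}
\PP(\|Ma\|_\infty>t/r)\le Cgr^{-4}e^{-ct^2},\qquad \EE\|Ma\|_\infty^2\le Cr^{-2}\log(g/r).
\end{equation}

\begin{definition}
A multilinear form $Q$ on $B(X)$ is equibounded provided, for each $j$,
\[
|Q(a_1,\dots,a_k)|\le C\|a_j\|_1\prod_{i\ne j}\|a_i\|_\infty.
\]
A form-valued function on a supremum norm ball is tame provided the function and each of its derivatives are uniformly equibounded. Differentiation directions are counted as slots, and vectors and operators are regarded as forms.
\end{definition}

Precompose with the harmonic projection and apply multilinear interpolation. An equibounded form is then bounded by $C\prod\|a_i\|_{p_i}$ whenever $\sum1/p_i=1$. By duality, the contraction of two equibounded forms along one pair of slots is equibounded.

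\begin{lemma}\label{tame}
In the Bers coordinate $\mu\mapsto X_\mu$, $\mu\in B(X)$, the metric tensor is tame on a ball $\|\mu\|_\infty<c$.
\end{lemma}
\begin{proof}
Let $\Xi(\mu,\nu)$ be the difference of the two projective structures on $X_\mu$ given by simultaneous uniformization with $\overline{X_\nu}$ and with $\overline X$. It is a quadratic differential, holomorphic in $(\mu,\bar\nu)$, with supremum norm bounded by the Kraus-Nehari inequality. By McMullen's theorem, $\Xi(\mu,\mu)$ is a $(1,0)$-form whose differential is a constant multiple of the K\"ahler form \cite{Mc}. The Hermitian metric is thus a multiple of $\partial_{\bar\nu}\Xi$ at $\nu=\mu$.

Write $\lambda|dz|$ for the hyperbolic metric of $X$. The metric $\lambda|dz+\mu\,d\bar z|$ is conformal on $X_\mu$ and has curvature $-1+O(\|\mu\|_\infty)$. By the Schwarz lemma the map $X\to X_\mu$ is $2$-bi-Lipschitz for small $\|\mu\|_\infty$. The coordinate field $a$ is represented on $X_\mu$ by a differential of modulus $|a|/(1-|\mu|^2)$. Its pairing with $\Xi$ is therefore at most $C\|a\|_1$. Cauchy's estimates now bound each derivative of the metric, with the $L^1$ norm on one holomorphic slot. The K\"ahler symmetries and conjugation move that norm to any other slot.
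\end{proof}

Let $\gamma$ be a geodesic with velocity $v$ and a parallel frame. For a field $\zeta$ along $\gamma$, set $\gamma_\zeta=\exp_\gamma\zeta$. We identify tangent spaces by parallel transport along $\sigma\mapsto\exp\sigma\zeta$. The velocity, covariant derivative and Jacobi operator of $\gamma_\zeta$ have the form
\[
V=A_\zeta v+B_\zeta\dot\zeta,\qquad \nabla_t=\partial_t+\Omega_\zeta,\qquad K_\zeta=-R(\cdot,V)V\ge0.
\]
The operators $A_\zeta-1$ and $B_\zeta-1$ vanish to second order at $\zeta=0$. The operator $\Omega_\zeta$ is skew and vanishes at $\zeta=0$. We write $K=K_0$.

\begin{lemma}\label{paths}
For $\|\zeta\|_\infty<c$ the surface $\exp\zeta$ is defined and is $2$-bi-Lipschitz to the initial surface, and parallel transport changes supremum norms by a bounded factor. For $\|v\|_\infty,\|\dot\zeta\|_\infty\le1$, the quantities $V,B_\zeta,\Omega_\zeta,K_\zeta$ are tame functions of $(\zeta,\dot\zeta)$.
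\end{lemma}
\begin{proof}
A Neumann series shows that the inverse metric is tame on a smaller ball. The Christoffel symbols, the curvature and its covariant derivatives are formed by successive contractions, with no traces, and so are tame. Geodesics, parallel fields and Jacobi fields solve equations with tame coefficients. Their derivatives in the initial data solve linear equations with equibounded coefficients, and Gronwall's inequality applies. Transport is bounded on $L^\infty$ in both directions, by reversing the geodesic. Finally $\Omega_\zeta$ is, up to sign, the integral in $\sigma$ of the curvature evaluated on $\zeta$ and the velocity of $\gamma_{\sigma\zeta}$.
\end{proof}

We use the lemma in a scaled form. Suppose $w\ge\|v\|_\infty$, and set
\[
S_p(\zeta)=w\|\zeta\|_p+\|\dot\zeta\|_p,\qquad S=S_2.
\]
As functions of $(v,\dot\zeta)$, the quantities $V,\Omega_\zeta$ have degree one, while $K_\zeta,\|V\|^2$ have degree two. The following {\it Taylor rule} holds for $S_\infty(\zeta)\le cw$. A derivative or Taylor remainder of order $k\ge1$ of a quantity of degree $d$ is bounded by $Cw^{d-k}$, times $k$ factors $S_{p_i}$, times the norms of the remaining slots. Any H\"older exponents may be used.

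For example, the function $k(\sigma)=\langle K_{\sigma\zeta}J,J\rangle$ satisfies $0\le k\le Cw^2\|J\|^2$ and $|k''|\le CS_\infty(\zeta)^2\|J\|^2$. Glaeser's inequality for non negative functions \cite{Gl} gives
\begin{equation}\label{glaeser}
\Big|\frac d{d\sigma}\langle K_{\sigma\zeta}J,J\rangle^{1/2}\Big|\le CS_\infty(\zeta)\|J\|.
\end{equation}

We also need functions on $\mathcal T$ whose differentials detect the supremum norm. Let $q$ be a quadruple of elements of the fundamental group with distinct attracting fixed points, taken up to simultaneous conjugation. Let $h_q$ be the cross ratio of the fixed points. Let $\mathcal Q_D(X)$ be the set of $q$ whose four elements move some common point by at most $D$. Counting orbit points over a net shows that $\#\mathcal Q_D(X)\le(g/r)^Ce^{4D}$.

\begin{lemma}\label{cross}
For a geodesic-length function $\ell$, each covariant derivative of $\log\ell$ is bounded by $C\prod\|a_i\|_\infty$. The same bounds hold for $h_q$ where its value is in a given compact subset of $\mathbb R-\{0,1\}$. There is such a compact set as follows. For $D=C(1+\operatorname{diam}X)$ and each $a\in B(X)$, some $q\in\mathcal Q_D(X)$ has $h_q(X)$ in the set and $\|a\|_\infty\le C|dh_q(a)|$.
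\end{lemma}
\begin{proof}
Both functions extend holomorphically in $(\mu,\bar\nu)$ by simultaneous uniformization. The complex length has positive real part, and the cross ratio omits $0,1,\infty$. The Schwarz lemma, Cauchy's estimates and Lemma \ref{tame} give the derivative bounds.

Normalize $\|a\|_\infty=|a(x)|=1$ and give the circle at infinity the visual metric from $x$. We claim that for a universal $\delta$, each $\delta$-dense set contains four $\delta$-separated points whose cross ratio has derivative at least $\delta$ in modulus. Otherwise a normal families limit gives a non zero bounded harmonic differential on the disc for which all cross ratios are stationary. Such a differential is infinitesimally trivial and hence zero, a contradiction.

A lift of a shortest closed geodesic passes within $\operatorname{diam}X$ of any given point. Take the point at distance $\operatorname{diam}X+C$ from $x$ in a given direction. One endpoint of the lift is then within $\delta$ of that direction, and the corresponding group element moves $x$ by at most $D$.
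\end{proof}

Let $\bD=(\bD^h,\bD^v)$ be the covariant derivative on the tangent bundle, with horizontal and vertical vectors each identified with elements of $B(X)$. Let $N(X)$ be the number of primitive closed geodesics of length at most one, and set $W=\max(1/r,N,\|v\|_\infty)$.

\begin{definition}\label{regular}
A smooth real function $f$ on $T\mathcal M_g$ is $m$-regular provided, for $k=1,2,3$, each $j$, and all horizontal or vertical vectors $a_i$,
\[
|\bD^kf(a_1,\dots,a_k)|\le W^m\|a_j\|\prod_{i\ne j}\|a_i\|_\infty.
\]
\end{definition}

Up to constant factors, the following functions are regular with $m$ independent of $g$. The first is $\sum_\alpha u(\ell_\alpha,d\ell_\alpha(v))$, for $u$ smooth with compact support in $(0,1)\times\mathbb R$; apply Lemma \ref{cross} and (\ref{sup}). The second is $g^{-1/2}\nabla^kR$, evaluated on copies of $v$ and $iv$; place two slots in $L^2$ and use $\|a\|\le C\sqrt g\|a\|_\infty$ for one of them.

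\section{Sectional curvature for a random direction.}

We use three facts about the Weil-Petersson probability measure. The number of primitive closed geodesics below a given length has moments bounded in $g$ \cite[Section 4]{MP}. Also, for a constant $\lambda_0>0$,
\begin{equation}\label{random}
\PP(r<x)\le Cx^4,\qquad \PP(\lambda_1(X)<\lambda_0)\le Cg^{-1/2}.
\end{equation}
The first bound is \cite[Theorem 4.2]{Mir}. The second is Mirzakhani's Cheeger estimate with the error retained, as we now recall. If $\lambda_1$ is small enough, then for some $j$ a simple multigeodesic of length at most $j/10$ divides $X$ into two connected pieces, the smaller of area $2\pi j$ \cite[Section 4]{Mir}. The volumes satisfy
\[
V_{h,k}(x)\le Ce^{\sum x_i/2}(2h-3+k)!\,(4\pi^2)^{2h-3+k},\quad V_g\ge cg^{-1/2}(2g-3)!\,(4\pi^2)^{2g-3};
\]
see \cite{Mir,MZ} and \cite[Section 1]{LW}. By Mirzakhani's integration formula, the expected number of such multigeodesics is at most
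\[
C\sqrt g\,\sum_{j=1}^{g-1}e^{j/5}\binom{2g-3}{j}^{-1}\le Cg^{-1/2}.
\]

\begin{theorem}\label{curv}
There is a constant $A_0$ as follows. Let $g$ be large, $\lambda_1(X)\ge\lambda_0$ and $r\ge1/g$. With probability at least $1-1/g$, the Jacobi operator of a standard Gaussian vector $\mu\in B(X)$ satisfies $K\ge L^{-A_0}r^2$ on $\mu^\perp$.
\end{theorem}
\begin{proof}
We begin with a Poincar\'e inequality for the thick part. Fix a small $\delta$. About each geodesic of length less than $\delta/2$, remove the collar bounded by the two equidistant circles of length $\delta$. Call the remainder $X_0$. Each removed collar has modulus at least $c/\delta$. The adjacent annuli, extending to the circles of length one, are disjoint, with area at least $c$ and modulus between $c$ and $C/\delta$. By Fourier series, the harmonic extension of a function $u$ across the removed collars has energy at most
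\[
C\int_{X_0}|\nabla u|^2+C\delta\int_{X_0}|u|^2.
\]
Apply the spectral gap to the extension of a function with mean zero on $X_0$. For small $\delta$ the last term is absorbed, and $X_0$ has a uniform Poincar\'e inequality. Applied to distance cutoffs, the inequality gives exponential growth of area. Thus for $\varrho=C\log L$ and $x\in X_0$, the ball $B(x,\varrho)$ meets $X_0$ in area at least $L^2$.

Next we show that $\EE|\mu(y)|^2\ge c$ for $y\in X_0$. Take a coordinate $z$ on a disc of fixed radius about $y$, and a cutoff $\eta$ on the disc. Solve for $u$ of mean zero so that $\phi=\eta\log|z|^2+u$ satisfies
\[
\Delta\phi=4\pi\delta_y-4\pi/\operatorname{Area}X.
\]
The spectral gap bounds $u$ in $L^2$, and interior estimates bound $u$ near $X_0$. The maximum principle bounds $u$ in the collars, which have width at most $CL$. H\"ormander's estimate provides a quadratic differential $s$ with $\bar\partial s=\bar\partial(\eta\,dz^2)$ and $\int|s|^2e^{-\phi}\le C$. Then $s(y)=0$, and $\eta\,dz^2-s$ is holomorphic with bounded norm. This proves the claim.

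Let $k(x,y)$ be the sum of $e^{-2d}$ over the geodesic arcs from $x$ to $y$, where $d$ is the length. Then $|\nabla_xk|\le2k$. Set $M(x)=\int k(x,y)|\mu(y)|^2$. At distance $d$ from $X_0$, the bound (\ref{sup}) gives $\EE|\mu|^2\le C\min(e^d,g^2)$. Hence $\EE M\le CL$ on $X_0$. The quadratic form $\int_{B(x,\varrho)}|\mu|^2$ has eigenvalues at most one and mean at least $cL^2$. Apply the tail bounds for Gaussian quadratic forms on a net of $X_0$. With the required probability, for all $x\in X_0$,
\begin{equation}\label{typ}
\int_{B(x,\varrho+1)}|\mu|^2\ge1,\qquad L^{-C}\le M(x)\le L^3,\qquad \|\mu\|^2\ge n/2.
\end{equation}

Let $\mathcal G=2(2-\Delta)^{-1}$, whose kernel is at least $ck$. For $\nu\perp\mu$ and $\iota=\Im(\mu\bar\nu)$, the Tromba-Wolpert formula \cite{Wchern} can be written as
\[
\kappa:=\langle K\nu,\nu\rangle=c\iint\mathcal G(x,y)\,|\mu(x)\nu(y)-\nu(x)\mu(y)|^2+8c\int\iota\,\mathcal G\iota .
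\]
Let $z(x)\in\mathbb C$ minimize $\int k(x,y)|\nu(y)-z\mu(y)|^2$, and let $E(x)$ be the minimum. We have
\[
\int|\mu|^2E\le C\kappa,\qquad |\nabla E|\le2E,\qquad |\nabla z|^2\le 4E/M.
\]
The first two bounds and (\ref{typ}) give $\int_{X_0}E\le L^C\kappa$. The third bound and the Poincar\'e inequality then give $\int_{X_0}|z-z_0|^2\le L^C\kappa$ for a constant $z_0$. Therefore
\[
\int_{X_0}\int_X k(x,y)|\nu(y)-z_0\mu(y)|^2=\int_{X_0}\big(E+M|z-z_0|^2\big)\le L^C\kappa.
\]
A point $y$ at depth $t$ in a removed collar has $e^{-t}\ge cr^2$. In the universal cover, the preimage of $X_0$ has area at least $ce^t$ within distance $t+C$ of $y$. Hence $\int_{X_0}k(x,y)\,dx\ge cr^2$ for all $y$, and $\|\nu-z_0\mu\|^2\le L^Cr^{-2}\kappa$. It remains to bound the component of $\nu$ along $i\mu$. Its square is $(\int\iota)^2/\|\mu\|^2$. This is at most $C\kappa$, since $\mathcal G$ is a positive operator fixing the constants.
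\end{proof}

\section{The index form of a random geodesic.}

Fix a small $\epsilon>0$, depending only on $m$. Through Section \ref{compare} we assume that $g$ is large and
\[
L^{A_0+2}\le T^\epsilon,\qquad T\le g^\epsilon.
\]
We write $x\lesssim y$ for $x\le T^{C\epsilon}y$, with $C$ independent of $\epsilon$. The number $\epsilon$ is chosen last, so that each such factor is less than $T^{1/1000}$. A factor $T^Cg^{-1/2}$ is smaller than any power of $T$ that occurs, and is called {\it negligible}. Set
\[
w=T^\epsilon/r,\qquad \tau=T^{1/5}.
\]
In particular $\|a\|_\infty\le w\|a\|$. To allow slight changes of speed, we give $T\mathcal M_g$ the invariant probability measure with density proportional to $\rho(v)=\exp(-|\,\|v\|^2-n|)$.

\begin{lemma}\label{good}
Outside a set of probability $C_\epsilon T^{-\epsilon}$, the geodesic $\gamma:[0,T]\to\mathcal T$ has the following properties.
\begin{enumerate}[\upshape(i)]
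\item At all times $|\,\|v\|^2-n|\le T^\epsilon$ and $\|v\|_\infty\le w$, and at most $T^\epsilon$ primitive closed geodesics have length at most $2$.
\item $\int_0^Tw^4\lesssim T$ and $w\lesssim T^{1/3}$.
\item $K\ge w^{-2}$ on $v^\perp$, except for a set of times of measure $T^{-100}$.
\item At the integer multiples of $T^{-2/5}$, the surface has diameter at most $CL$.
\end{enumerate}
\end{lemma}
\begin{proof}
The variable $\|v\|^2-n$ has exponential tails, and the direction of $v$ is that of a Gaussian vector. By Lemma \ref{paths}, lengths and $\|v\|_\infty$ change by bounded factors in time $c/(1+\|v\|_\infty)$. If one of the last two conditions of (i) fails, then during such an interval the orbit lies in a set $\mathcal B$ defined by the same failure with modified constants. By invariance, the probability of this event is at most
\[
CT\,\EE\big((1+\|v\|_\infty)1_{\mathcal B}\big)\le CT\big(L\,\PP(\mathcal B)\big)^{1/2}.
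\]
By (\ref{gauss}), (\ref{random}) and the moment bounds, $\PP(\mathcal B)\le T^{-10}$.

By (\ref{random}) the function $r^{-4+\epsilon}$ has bounded mean, so we may assume $\int r^{-4+\epsilon}\le T^{1+\epsilon}$. By (i), $w$ changes by a bounded factor in time $c/w$. Hence $w^{3-\epsilon}\lesssim T$, and (ii) follows. Theorem \ref{curv}, (\ref{random}) and Markov's inequality give (iii). A spectral gap gives exponential growth of balls, and thus diameter at most $C\log(g/r)$. Now (iv) follows from (\ref{random}).
\end{proof}

We call such a geodesic {\it good}, and fix one. Let $\mathcal E$ be the Hilbert space of fields vanishing at $0$ and $T$, with the index form
\[
\|J\|_E^2=\int_0^T\|\dot J\|^2+\langle KJ,J\rangle.
\]
The space is the orthogonal sum of the transverse fields and the longitudinal fields $u(t)\hat v$, where $\hat v=v/\|v\|$. The longitudinal fields have no curvature, but $\|\hat v\|_\infty$ is negligible.

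Set $\kappa(t)=w^{-2}$ if $w\le\tau$ and the bound of (iii) holds at $t$. Set $\kappa(t)=0$ otherwise. By (ii) the second case has measure $\lesssim\tau$. Each time thus lies in an interval of length $T^{C\epsilon}\tau$, on half of which $\kappa\ge\tau^{-2}$. It follows that
\begin{equation}\label{sob}
u(t)^2\lesssim\tau\int_0^T\dot u^2+\kappa u^2.
\end{equation}

Let $G(t,t')$ be the Dirichlet Green's kernel of $H_0=-\partial_t^2+K$. Write $G=G(t,t)$ and $G'=\partial_1G(t-0,t)$. Let $U_+$ and $-U_-$ be the logarithmic derivatives of the Jacobi matrices vanishing at $0$ and at $T$. Then
\[
G=(U_++U_-)^{-1},\qquad G'=U_+G=1-U_-G.
\]
Since $0\le K\le Cw^2$, Riccati comparison gives $0\le U_+\le Cw$ for $t\ge1$, and the same for $U_-$ for $t\le T-1$. By (\ref{sob}), $\|G\|\lesssim\tau$ and $\|G'\|\lesssim\tau w$ on $v^\perp$. Both operators are bounded by $T$ on $\hat v$. Now use the identity $\tr M=\EE\langle Ma,a\rangle$ and (\ref{gauss}). If $|\langle Ma,a'\rangle|\le\Theta\|a\|_\infty\|a'\|_\infty$, then
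\begin{equation}\label{trace}
|\tr M|\le\Theta w^2,\qquad|\tr MG|\lesssim\Theta\tau w^2,\qquad|\tr MG'|\lesssim\Theta\tau w^3.
\end{equation}

Define $b\in\mathcal E$ and $\beta$ by
\[
\langle b,J\rangle_E=\frac d{d\sigma}\Big|_{0}\int_0^T\tr\big(K_{\sigma J}G-2\Omega_{\sigma J}G'\big),\qquad
\beta=\max\Big(T^{9/10},\,\sup_t\frac{\|b\|_\infty}w\Big).
\]
The field $b$ is the gradient of the logarithmic determinant of the index form. By the Taylor rule and (\ref{trace}), the functional is $\int\langle f_0,J\rangle+\langle f_1,\dot J\rangle$, with $\|f_0\|_\infty\lesssim\tau w^4$ and $\|f_1\|_\infty\lesssim\tau w^3$. Thus $\partial_t(\dot b-f_1)=Kb-f_0$, where $\|Kb\|_\infty\le C\beta w^3$. Average over an interval of length $c/w$, on which the supremum norms are comparable. Since $\tau w\le\beta$, we find
\begin{equation}\label{b}
S_\infty(b)\lesssim\beta w^2.
\end{equation}

\section{The variation of geodesics by a force.}

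Let $\eta$ be smooth with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\theta_0=\prod\eta(T^\epsilon\ell)$, the product over primitive closed geodesics. For $\theta=1$ or $\theta=\theta_0$, we consider paths whose velocity satisfies
\begin{equation}\label{forced}
\nabla_tV+\theta F=0.
\end{equation}
The force $F$ is a bounded measurable function of $t$ times a smooth function of position and non zero velocity. The {\it tube} about $\gamma$ is defined by $S(\zeta)\le wT^{-2/3}$. Set
\[
s_1=T^{-9/10},\qquad s_2=T^{-24/25}.
\]

\begin{definition}\label{adm}
A force is admissible for $\gamma$ provided $\int|\langle F,V\rangle|\le1$ for paths in the tube, and in the tube, for $0\le j\le k\le2$,
\[
|\langle\bD^kF(a_1,\dots,a_k),a_0\rangle|\le\psi(t)\|a_j\|\prod_{i\ne j}\|a_i\|_\infty,
\]
with $\theta$ and $\psi$ of one of two types.
\begin{enumerate}[\upshape(a)]
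\item Short: $\theta=1$, $\psi$ is supported in a unit interval, $\psi\lesssim T^{-1/2}$ and $\int\psi\lesssim s_1$. We set $\alpha=T^{-7/10}$.
\item Long: $\theta=\theta_0$, $F\perp V$ and $\psi\lesssim s_2$. The bounds are required only at times when the tube meets the support of $\theta_0$, and $\psi=0$ at other times. We set $\alpha=s_2$.
\end{enumerate}
\end{definition}

For a long force, $w\lesssim1$ on the support of $\psi$. By Lemma \ref{cross}, the derivatives of $\theta_0$ in the tube are $\lesssim\prod\|a_i\|_\infty$.

\begin{lemma}\label{solve}
For an admissible force, equation \textup{(\ref{forced})} has a solution $\gamma_\zeta$ with the endpoints of $\gamma$, such that
\[
S(\zeta)\lesssim w\alpha,\qquad\|\zeta\|_E^2\lesssim\alpha\int\psi+T\alpha^4,\qquad\big|\|V\|^2-\|v\|^2\big|\le C.
\]
The linearized operator, as a form on $\mathcal E$, is $1+\mathcal N$ with $\|\mathcal N\|\le1/2$. The Hilbert-Schmidt norm of $\mathcal N-\mathcal N^*$ is at most one.
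\end{lemma}
\begin{proof}
We establish the estimates for any solution in the tube. They place the solution in the interior of the tube, with invertible linearization. The continuity method for the forces $\lambda F$, $0\le\lambda\le1$, then gives existence.

For the action $\mathcal A(\zeta)=\frac12\int\|V\|^2$, the equation is
\begin{equation}\label{weak}
\mathcal A'(\zeta)J=\int\theta\,\langle F,B_\zeta J\rangle.
\end{equation}
Take $J=u(t)v$, with $u$ a Green's function of $-\partial_t^2$. The left side is the value of $\langle\zeta,v\rangle$ at the pole, plus $O(\int S(\zeta)^2S_\infty(J)/w)$. Also $|\langle F,B_\zeta v\rangle|\le|\langle F,V\rangle|+C\psi S(\zeta)$. Hence $|\langle\zeta,v\rangle|\le T^C$, and the longitudinal part of $\zeta$ is negligible.

Let $d=\|\zeta\|$, and let $V_\sigma$ be the velocity of $\gamma_{\sigma\zeta}$. The second variation formula for the segments $\sigma\mapsto\exp\sigma\zeta$ is
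\begin{equation}\label{second}
\tfrac12(d^2)''=\int_0^1\big(\|\nabla_\sigma V_\sigma\|^2+\langle K_{\sigma\zeta}\zeta,\zeta\rangle\big)d\sigma-\theta\langle F,\zeta\rangle.
\end{equation}
The integral of the first term is at least $\dot d^{\,2}$. Where $\kappa\ne0$ we have $S_\infty(\zeta)\le w^2T^{-2/3}\le T^{-1/15}\kappa^{1/2}$. By (\ref{glaeser}), it follows that $\ddot d\ge\kappa d/4-\psi$ wherever $d\ge T^{-50}$. Let $\Gamma$ be the Green's kernel of $-\partial_t^2+\kappa/4$. It satisfies $\Gamma\lesssim\tau$ by (\ref{sob}), and $\int\Gamma\kappa\le4$. The maximum principle gives $d\le T^{-50}+\int\Gamma\psi$. For a short force this is $\lesssim\tau s_1=\alpha$. For a long force $\psi\lesssim s_2\kappa$ off a set of measure $T^{-100}$, and again $d\lesssim\alpha$.

Next $\dot V=-\theta F-\Omega_\zeta V$, with $\|\Omega_\zeta V\|\le Cw^2d$, and $\|V-v-\dot\zeta\|\le Cwd$. An average over an interval of length $c/w$ gives $\|\dot\zeta\|\lesssim w\alpha$. In particular $S_\infty(\zeta)\lesssim w^2\alpha$, which is less than one. Integrate (\ref{second}), using (\ref{glaeser}) and $\nabla_\sigma V_\sigma=\dot\zeta+O(S_\infty(\zeta)d)$. The result is the bound for $\|\zeta\|_E$. The mean of $\|V\|^2-\|v\|^2$ is $O(T^{-1}\int S(\zeta)^2)$, and its variation is at most $2$.

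The linearized form is $I_\zeta-\mathcal F$, where
\begin{align*}
I_\zeta(J,J)&=\int\|\dot J+\Omega_\zeta J\|^2+\langle K_\zeta J,J\rangle,\\
\mathcal F(J,J')&=\int\big\langle\theta\,\bD^hF\,J+\theta\,\bD^vF(\dot J+\Omega_\zeta J)+d\theta(J)F,\,J'\big\rangle.
\end{align*}
For transverse $J$, we have
\[
\int S_\infty(\zeta)^2\|J\|^2\lesssim\alpha^2\tau T\|J\|_E^2\le T^{-1/5}\|J\|_E^2.
\]
By (\ref{glaeser}), $I_\zeta-I_0$ has norm $\lesssim T^{-1/10}$ on transverse fields. If one argument is longitudinal, place it in $L^\infty$; the difference is then negligible.

Write $\mathcal F=\int\langle M_0J+M_1\dot J,J'\rangle$. A form $\int\langle Mu,J'\rangle$ on $L^2(dt)\times\mathcal E$ has squared Hilbert-Schmidt norm $\int\tr M^*GM$. The terms containing $\bD F$ satisfy $\|M^*a\|\le C\psi\|a\|_\infty$, and (\ref{trace}) gives $\tr M^*GM\lesssim\tau w^2\psi^2$. The rank one term has the same bound, since $F\perp V$ for a long force.

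On transverse fields, the map $J\mapsto(J,\dot J)\in L^2(\operatorname{supp}\psi)$ has squared norm $\lesssim\tau$ for a short force and $\lesssim1$ for a long force. On longitudinal fields its norm is at most $CT$, while $M_i\hat v$ is negligible. The squared Hilbert-Schmidt norm of $\mathcal F$ is therefore $\lesssim\tau^2T^{2/3}T^{-1/2}s_1=T^{-1/3}$ in the short case, and $\lesssim\tau Ts_2^2\le T^{-1/3}$ in the long case. Since $I_\zeta$ is symmetric, the conclusions follow.
\end{proof}

Let $\mathcal D^+$ be the absolute Jacobian of the final position of this solution as a function of the initial velocity. Let $\mathcal D^-$ be the absolute Jacobian of the initial position as a function of the final velocity. For the geodesic the two have a common value $\mathcal D_0$. Define along $\gamma$
\[
a^+_F=\langle b,F\rangle-\tr(\bD^hF\,G+\bD^vF\,G'),\qquad a^-_F=a^+_F+\tr\bD^vF.
\]

\begin{lemma}\label{det}
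With $d\theta(GF)$ evaluated along $\gamma$,
\[
\log\frac{\mathcal D^\pm}{\mathcal D_0}\le\int_0^T\big(\theta(\gamma_\zeta)\,a^\pm_F-d\theta(GF)\big)+C+\beta T^{-0.91}.
\]
\end{lemma}
\begin{proof}
The linearized operator is $H_0+\mathcal V$, where $\mathcal V=N_0+N_1\partial_t$ and
\begin{align*}
N_0&=K_\zeta-K-\dot\Omega_\zeta-\Omega_\zeta^2-\theta(\bD^hF+\bD^vF\,\Omega_\zeta)-F\otimes d\theta,\\
N_1&=-2\Omega_\zeta-\theta\,\bD^vF.
\end{align*}
We use a version of the Gelfand-Yaglom formula \cite{GY},
\begin{equation}\label{gy}
\log(\mathcal D^+/\mathcal D_0)=\int\tr(N_0G+N_1G')+\log|{\det}_2(1+\mathcal N)|.
\end{equation}
To verify it, consider $H_0+z\mathcal V$, with Green's operator $G_z$. By variation of parameters, $\partial_z\log\mathcal D^+=\int\tr(N_0G_z+N_1G_z')$. The second derivative is $-\operatorname{Tr}(G_z\mathcal V)^2$. This is also the second derivative of the logarithm of the regularized determinant $\det_2(1+z\mathcal N)$, whose first derivative vanishes at $z=0$.

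Let $P\ge1/2$ be a symmetric matrix and $Q$ a skew matrix. Then
\[
|\det(P+Q)|=\det P\,|\det(1+P^{-1/2}QP^{-1/2})|\le\exp\big(\tr(P-1)+2\|Q\|_{HS}^2\big).
\]
By finite rank approximation and Lemma \ref{solve}, the last term of (\ref{gy}) is at most $C$. Only this upper bound is needed.

We now expand the integral. Since $G$ is symmetric, $\tr\dot\Omega_\zeta G=0$. The linear parts of $K_\zeta$ and $\Omega_\zeta$ contribute $\langle b,\zeta\rangle_E$. For the remaining terms apply (\ref{trace}) with the following values of $\Theta$, up to constants:
\begin{itemize}
\item $S(\zeta)^2$, for $\Omega_\zeta^2$ and for the remainder of $K_\zeta$;
\item $S(\zeta)^2/w$, for the remainder of $\Omega_\zeta$;
\item $\psi S(\zeta)$, for $\bD^vF\,\Omega_\zeta$ and for the change of $\bD F$ from $\gamma$ to $\gamma_\zeta$.
\end{itemize}
The factor $\theta(\gamma_\zeta)$ is left unchanged. The change of $d\theta(GF)$ is $\lesssim\tau\alpha\psi$. The total error is
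\[
\lesssim\tau T\alpha^2+\tau\alpha\int\psi w^4\lesssim T^{-1/15}.
\]

It remains to evaluate $\langle b,\zeta\rangle_E$. By the Taylor rule and (\ref{b}),
\[
\big|\mathcal A'(\zeta)b-\langle b,\zeta\rangle_E-\tfrac12\mathcal A'''(0)(b,\zeta,\zeta)\big|\le C\int \frac{S(\zeta)^2S_\infty(\zeta)S_\infty(b)}{w^2}\lesssim\beta T\alpha^3.
\]
The form $I_\zeta$ is the covariant Hessian of $\mathcal A$. In normal coordinates at a critical point, it agrees with the coordinate Hessian to first order. Hence $\mathcal A'''(0)(b,\zeta,\zeta)=\frac d{d\sigma}|_0I_{\sigma b}(\zeta,\zeta)$. By (\ref{glaeser}) and (\ref{b}), this is bounded by
\[
C\int S_\infty(b)\|\zeta\|\big(\|\dot\zeta\|+\langle K\zeta,\zeta\rangle^{1/2}\big)\lesssim\beta\alpha T^{1/2}\|\zeta\|_E.
\]
In (\ref{weak}) with $J=b$, replace $B_\zeta$ by the identity and $F$ by its value on $\gamma$. The error is at most $C\int\psi S(\zeta)\|b\|_\infty\lesssim\beta\alpha\int\psi w^2$. For a short force the three errors are, in order,
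\[
\lesssim\beta T^{-11/10},\qquad\lesssim\beta T^{-1},\qquad\lesssim\beta T^{-14/15}.
\]
For a long force each is $\lesssim\beta Ts_2^2=\beta T^{-23/25}$. This proves the bound for $\mathcal D^+$.

The numbers $\mathcal D^\pm$ are absolute determinants of off-diagonal blocks of the fundamental matrix and of its inverse. Liouville's formula and Jacobi's identity for minors give $\mathcal D^-=\mathcal D^+\exp\int\theta\tr\bD^vF$, with the integral along $\gamma_\zeta$. The change of the trace from $\gamma$ to $\gamma_\zeta$ is again bounded by (\ref{trace}).
\end{proof}

\section{Comparing endpoint distributions.}\label{compare}

Fix a force and an initial surface in $\mathcal T$, and distribute the initial velocity with density proportional to $\rho$. Consider the absolutely continuous part of the law of the forced position at time $T$. Let $\Lambda^+(\gamma)$ be its density relative to the law of the free position, evaluated at $\gamma(T)$. Define $\Lambda^-$ in the same way from the final surface, with time reversed. Total mass is at most one, and the geodesic flow preserves the measure. Therefore
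\[
\EE\Lambda^\pm\le1.
\]
The geodesic with given endpoints is unique, while the forced density is at least the contribution of $\gamma_\zeta$. If $\gamma$ is good and the force is admissible, Lemmas \ref{solve} and \ref{det} give
\begin{equation}\label{ratio}
-\int_0^T\big(\theta(\gamma_\zeta)\,a^\pm_F-d\theta(GF)\big)\le\log\Lambda^\pm+C+\beta T^{-0.91}.
\end{equation}

\begin{lemma}\label{beta}
Outside a set of probability $1/g$, good geodesics have $\beta\lesssim T^{9/10}$.
\end{lemma}
\begin{proof}
Let $t_0$ be a multiple of $T^{-2/5}$, with $I=[t_0,t_0+T^{-2/5}]\subset[0,T]$. Let $w_0\in[1,T]$ be a power of two. Consider the forces
\[
F=\pm T^{-1/2}w_0^{-1}1_I(t)\grad h_q.
\]
Take $D=CL$, as provided by Lemmas \ref{cross} and \ref{good}(iv). In forming $\Lambda^+$, count only paths for which $r\ge1/g$ and $q\in\mathcal Q_{2D}$ at time $t_0$. A path is free until $t_0$, and so each initial velocity is counted for at most $g^C$ quadruples. The sum of $\Lambda^+$ over all the forces thus has expectation at most $g^C$. Outside a set of probability $1/g$, each $\log\Lambda^+$ is at most $CL$.

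Given a good geodesic and $t_0$, choose $w_0$ comparable to $w(t_0)$, and choose $q$ by Lemma \ref{cross} for the vector $b(t_0)$. By that lemma the force is short and admissible. The solution $\gamma_\zeta$ is counted, since its surface at $t_0$ is $2$-bi-Lipschitz to $\gamma(t_0)$. By (\ref{trace}), the trace term of $a_F^+$ has integral $\lesssim s_1\tau w_0$, which is less than one. Apply (\ref{ratio}) with both signs to obtain
\[
T^{-1/2}w_0^{-1}\Big|\int_Idh_q(b)\Big|\le CL+\beta T^{-0.91}.
\]
By (\ref{b}), both $dh_q(b)$ and $b$, in the supremum norm, change by $\lesssim\beta w_0T^{-1/15}$ within time $2T^{-2/5}$ of $t_0$. Taking the supremum over $t_0$, we find
\[
s_1\beta\lesssim1+\beta T^{-0.91}+s_1\beta T^{-1/15}.
\]
Since $s_1=T^{-0.9}$, the last two terms are absorbed.
\end{proof}

\begin{proof}[Proof of \textup{(\ref{main})}.]
We first construct the force. Let $\tilde f(X)$ be the Gaussian average of $f$ on $B(X)$. For $a$ standard Gaussian, set
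\[
Y(X,v)=\int_0^\infty e^{-u}\,\EE\,\grad^vf\big(X,e^{-u}v+(1-e^{-2u})^{1/2}a\big)\,du.
\]
Mehler's formula gives $f-\tilde f=\langle Y,v\rangle-\tr\bD^vY$. For $Y^\perp=Y-\langle Y,v\rangle v/\|v\|^2$, we compute
\begin{equation}\label{div}
f-\tilde f+\tr\bD^vY^\perp=\frac{(\|v\|^2-n+1)\langle Y,v\rangle-\langle\bD^vY\,v,v\rangle}{\|v\|^2}.
\end{equation}
The Gaussian measure is parallel. By regularity and (\ref{gauss}), $Y$ satisfies the derivative bounds of Definition \ref{adm} with constant $\lesssim1$, in the part of the tube where $w\lesssim1$.

The same holds for $Y^\perp$, by the product rule. Indeed, $\langle Y,v\rangle$ and its derivatives are $\lesssim\sqrt n$ with all slots in $L^\infty$, and the derivatives are $\lesssim1$ with one slot in $L^2$. For the form $\langle v,\cdot\rangle/\|v\|^2$ the corresponding bounds are $C$ and $C/\sqrt n$. In this part of the tube the right side of (\ref{div}) is negligible. Also $\tr\bD^vY^\perp$ has mean zero on spheres, so an average of (\ref{div}) shows that $\theta_0(\bar f-\tilde f)$ is negligible.

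Write $a^\pm=\chi\,a^\pm_{Y^\perp}$. We restrict to the geodesics of Lemma \ref{beta}, for which $\beta T^{-0.91}\le1$. Consider the forces $\pm s_1\chi1_IY^\perp$ with $\theta=1$, where $I$ has length at most one and endpoints in $g^{-1}\mathbb Z$. Consider also the forces $\pm s_2\chi Y^\perp$ with $\theta=\theta_0$. Outside a set of probability $1/g$, all these forces have $\log\Lambda^\pm\le CL$.

The first forces are short and admissible provided $r\ge T^{-\epsilon}$ on $I$. For such intervals (\ref{ratio}) gives
\begin{equation}\label{prim}
\Big|\int_Ia^\pm\Big|\lesssim1/s_1.
\end{equation}
Since $|a^\pm|\le g$ on $I$, the restriction on the endpoints can be removed.

The second forces are long and admissible. For either sign, the function $u=\theta_0(\gamma_\zeta)-\theta_0(\gamma)$ satisfies $|u|+|\dot u|\lesssim s_2$. Its support is covered by $\lesssim T$ non overlapping intervals for which (\ref{prim}) holds. Integration by parts gives
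\[
s_2\Big|\int_0^Tu\,a^\pm\Big|\lesssim Ts_2^2/s_1=T^{-1/50}.
\]
We can thus replace $\theta_0(\gamma_\zeta)$ by $\theta_0(\gamma)$ in (\ref{ratio}). The left side is then odd in the force. Using both signs,
\[
\Big|\int_0^T\big(\theta_0\,a^\pm-\chi\,d\theta_0(GY^\perp)\big)\Big|\le CL/s_2.
\]
Subtract the two integrals. Since $a^--a^+=\chi\tr\bD^vY^\perp$, the identity (\ref{div}) gives
\begin{equation}\label{thick}
\Big|\frac1T\int_0^T\chi\,\big(\theta_0(f-\bar f)\big)\circ\varphi_t\,dt\Big|\lesssim T^{-1/25}
\end{equation}
outside a set of probability $C_\epsilon T^{-\epsilon}$.

Radial projection carries our measure to the Liouville measure of $\Sigma$. It multiplies speed and time by $1+O(T^\epsilon/n)$. Where the integrand is non zero, $f$ and $\bar f$ then change by at most $T^Cn^{-1/2}$, the cutoff changes by at most $T^C/n$, and $|f-\bar f|\lesssim\sqrt n$. Hence (\ref{thick}) also holds on $\Sigma$.

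By (\ref{random}), the set $\theta_0\ne1$ has probability at most $CT^{-2\epsilon}$. H\"older's inequality and invariance bound the contributions of this set and of the exceptional set by $C_\epsilon T^{-\epsilon(1-1/p)}\|f-\bar f\|_{L^p}$. This proves (\ref{main}) for $T\le g^\epsilon$. For larger $T$, divide $[0,T]$ into intervals of length between $g^\epsilon/2$ and $g^\epsilon$, use invariance, and decrease $c$.
\end{proof}

\section{Applications.}\label{appl}

We first show that the time scale is optimal. Let $u\ge0$ be a non zero smooth function with compact support in $(0,1)$, and set
\[
f=\sin\Big(\sum_\alpha u(\ell_\alpha)\,d\ell_\alpha(v)\Big).
\]
A fixed multiple of $f$ is regular, and $\bar f=0$ since $f$ is odd in $v$. By the Poisson law of \cite{MP}, with probability bounded below exactly one geodesic contributes, with $u(\ell_\alpha)\ge c$. Since $\|\grad\ell_\alpha\|^2\ge c\ell_\alpha$ \cite{Wbhv}, we have $\|f\|_{L^2}\ge c$. By Lemma \ref{cross}, the flow derivative of $f$ is at most $CN\|v\|_\infty^2$, which has mean at most $CL$. Hence $\int f\cdot f\circ\varphi_t$ is bounded below for $t\le c/L$. The corollary fails for geodesics of length $c\sqrt g/\log g$.

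Next consider $f=g^{-1/2}R(v,iv,v,iv)$, a normalization of the holomorphic sectional curvature in the direction of motion. Its vertical gradient on $\Sigma$ is at most $C\|v\|_\infty^2$. The spherical Poincar\'e inequality, (\ref{gauss}) and (\ref{random}) give $\|f-\bar f\|_{L^{3/2}}\le CL$. After decreasing $c$, the time averages of $f-\bar f$ have $L^1$ norm at most $\min(T,g)^{-c}$.

The theorem also applies to divergences on moduli space. For a vector field $Z$ on $\mathcal M_g$, the function $f=\langle\nabla_vZ,v\rangle$ is the flow derivative of $\langle Z,v\rangle$, and $\bar f=\dv Z$. If $f$ is $m$-regular, then for $T$ as in (\ref{main}),
\[
\Big\|\frac1T\int_0^T(\dv Z)\circ\varphi_t\,dt\Big\|_{L^1}\le\frac{1+\|f-\bar f\|_{L^p}}{\min(T,g)^c}+\frac{2\,\EE\|Z\|}T.
\]

\begin{proof}[Proof of the second theorem.]
With probability tending to one, $r\ge1/L$ and $\lambda_1\ge\lambda_0$. The Jacobi operator is at most $C\|v\|_\infty^2$. The curvature statement now follows from Theorem \ref{curv} and (\ref{gauss}), on dividing by $\|v\|^2$.

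We compute the exponents on $\Sigma$. By \cite{BMW} they exist and the flow is ergodic. Each positive exponent is the growth rate of a transverse Jacobi field with $\dot J=UJ$, where $U\ge0$ and $\dot U+U^2=K$.

For the upper bound, $U\le u$ for a positive solution of $\dot u+u^2=C\|v\|_\infty^2$. The time average of $u^2$ is at most $C\,\EE\|v\|_\infty^2\le CL$. Each exponent is therefore at most $C\sqrt L$.

For the lower bound, Theorem \ref{curv} and (\ref{random}) give $K\ge\kappa_0=cL^{-A_0}$ on $v^\perp$, over a subset $\Sigma_0$ of probability at least $1/2$. Then $U\ge u$, where $\dot u+u^2=\kappa_01_{\Sigma_0}$ and $u(0)=0$. We have $0\le u\le\kappa_0^{1/2}$, and the time average of $u^2$ is at least $\kappa_0/2$. Each positive exponent is therefore at least $\kappa_0^{1/2}/2$. Division by $\sqrt n$ gives the bounds for unit speed.
\end{proof}

\end{document}
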